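\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\e}{\varepsilon}
\newcommand{\di}{\mathrm d}
\DeclareMathOperator{\lin}{span}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{Limit behaviour of random walks on $\Z^m$\\ with intersecting membranes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Markov chains on $\Z^m$, or in a polyhedral cone, that are centred
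random walks away from finitely many hyperplanes (membranes) and follow
arbitrary periodic rules near them. The membranes may be two-sided, permeable or
reflecting, and the walker may slide along them. To each intersection of
membranes we attach an exponent $\alpha\geq0$. Apart from the borderline value
$\alpha=1$, we obtain a necessary and sufficient condition for the invariance
principle in every dimension: all exponents are less than $2$, and the effective
slide vanishes along every intersection with $\alpha>1$. The limit does not
depend on the rules near the intersections, and no semimartingale property is
required. If such a slide does not vanish, the walker moves along the
intersection at the rate $n^{\alpha/2+o(1)}$. Finally, in an iid network of
membranes the mean square of the maximal displacement is at least of order
$n^{4/3}$. This is the order conjectured for the randomly oriented Manhattan
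lattice, which is a special case.
\end{abstract}

\section{Introduction}

A random walk that is perturbed only on a hyperplane still has a Donsker limit,
but the limit remembers the perturbation. In dimension one it is the skew
Brownian motion of Harrison and Shepp \cite{HS}. Bogdanskii, Pavlyukevich and
Pilipenko \cite{BPP} treated a periodic two-sided membrane in $\Z^m$. They showed
that its microscopic structure is summarized by an effective permeability and an
effective slide.

The compartments of a tissue or of a porous material are bounded by many
membranes, and these membranes meet, see Novikov et al.\ \cite{Nov}. The same
geometry occurs in a queueing network, whose state is a walk in an orthant. It
also occurs for $m$ particles on $\Z$ with a short range interaction, whose joint
position is perturbed near the hyperplanes $z_i=z_j$.

At first sight the intersections should not matter. They have codimension at
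least two, so Brownian motion does not hit them, and a perturbation confined to
such a set is invisible in the limit, see Sz\'asz and Telcs \cite{ST} and the
references in \cite{BPP}. However, slides along the membranes can drive the
walker into an intersection. There it may be trapped, or carried away on a
super-diffusive scale.

In this paper we determine when this happens, for any finite arrangement of
rational hyperplanes through the origin and in any dimension. We prove that the
invariance principle holds in all the remaining cases. One borderline value of
an exponent is left undecided.

For one membrane, or for parallel ones, we refer to Atar and Budhiraja \cite{AB},
Aryasova et al.\ \cite{APP} and the review by Pilipenko \cite{Pil}. Intersections
are well understood in the plane. Varadhan and Williams \cite{VW} constructed
reflected Brownian motion in a wedge and found the thresholds of its exponent.
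Walks in a quadrant were studied by Fayolle et al.\ \cite{FMM}, Aspandiiarov
\cite{Asp} and Aspandiiarov et al.\ \cite{AIM}, and membranes on rays by Aryasova
and Pilipenko \cite{AP}.

In higher dimensions, the theory for reflecting polyhedra due to Taylor and
Williams \cite{TW}, Williams \cite{Wil} and Kang and Williams \cite{KW} concerns
semimartingale limits; in the orthant it requires a completely-$\mathcal S$
reflection matrix. Ramanan \cite{Ram} goes beyond semimartingales when the
extended Skorokhod map is well behaved. Kwon and Williams \cite{Kwon} treat smooth
cones, and Bass and Pardoux \cite{BP} treat piecewise constant coefficients
without local time terms. We know of no earlier necessary and sufficient
condition for the invariance principle in the presence of intersections of
positive dimension, even for reflected walks in $\Z^3_+$.

The use of the Krein--Rutman theorem at a conical point is taken from
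\cite{BP,Kwon,TW}, and the use of power Lyapunov functions from \cite{FMM,AIM}.
We apply these tools to the walk itself, so that no martingale problem has to be
posed at an intersection. The displacement along an intersection is controlled by
a corrector of linear growth.

\medskip\noindent
\textbf{Notation.} The symbol $\Rightarrow$ stands for weak convergence in the
Skorokhod space. A family is \emph{C-tight} if it is tight and its limit points
are continuous. We write $\P,\E$ for walks and $\bP,\bE$ for limit processes.
Positive constants $c,C$ may change from line to line, and $f\asymp g$ means
$cg\leq f\leq Cg$.

\section{Intersecting periodic membranes: the model and the main result}

Let $\cH$ be a finite set of pairwise non-proportional non-zero linear forms on
$\R^m$ with integer coefficients. Their kernels are the \emph{membranes}. Let $K$
be either $\R^m$ or a cone with non-empty interior cut out by some of the
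inequalities $h\geq0$, $h\in\cH$.

The signs of the forms divide $K$ into relatively open convex cones called
\emph{faces}. A face is a \emph{chamber} if it has codimension $0$, a
\emph{facet} if it has codimension $1$, and a \emph{junction} otherwise. We write
$G\succ F$ if $G\neq F$ and $F$ lies in the closure of $G$.

A state of the Markov chain $Z$ is a point $z\in K\cap\Z^m$ together with a mark
from a finite set. A mark may record, for instance, the side from which a
membrane was reached. Marks are suppressed in the notation. We make three
assumptions.

\medskip\noindent
\textbf{A}$_{\rm periodic}$. The steps are bounded by a constant $A$. There are
integers $N,q\geq1$ such that the marks available at $z$, and the law of the step
and of the next mark given the current mark, depend on $z$ only through
$z\bmod q$ and the numbers $(-N)\vee h(z)\wedge N$, $h\in\cH$.

\medskip\noindent
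\textbf{A}$_{\rm bulk}$. If $|h(z)|\geq N$ for all $h\in\cH$, then $z$ has only one
mark, and the step from $z$ has mean zero and a law that depends only on the
chamber. Its covariance matrix is denoted by $\Sigma(z)$.

\medskip
For a face $F$, choose $w\in F\cap q\Z^m$ and apply at $z$ the rule that $Z$ uses
at $z+nw$ for all large $n$. This defines the \emph{tangent walk} $Z^F$. It is a
chain of the same type on the cone $K+\lin F$, and its membranes are those that
contain $F$. The tangent walk at the smallest face is $Z$ itself.

\medskip\noindent
\textbf{A}$_{\rm irr}$. All tangent walks are irreducible.

\medskip
In particular $\Sigma$ is non-degenerate. The model of \cite{BPP}, when it is
irreducible and has bounded slides, is the case $\cH=\{z_1\}$.

For real $R\geq1$ put $Z_R(t)=Z([R^2t])/R$. We call $Z$ \emph{diffusive} if every
sequence $Z_{R_n}$ with $R_n\to\infty$ and bounded initial values $Z_{R_n}(0)$ is
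C-tight, and its limit points spend zero time on the membranes. We say that $Z$
satisfies the \emph{invariance principle} (IP) if there are laws $\bP_z$, $z\in K$,
of a continuous process that spends zero time on the membranes, such that
\[
Z_R\Rightarrow\bP_z\quad\text{whenever } R\to\infty \text{ and } Z_R(0)\to z.
\]
The IP holds for the tangent walk at a chamber by Donsker's theorem. It holds at
a facet $G$ by Proposition \ref{p:facet}, which describes the limit by one vector
$v_G$ combining the effective permeability and slide.

We now define the parameters of a junction $F$, assuming that the IP holds for
all $Z^G$ with $G\succ F$. Write $Z^F=(X,Y)$, where $X$ and $Y$ are the orthogonal
projections onto $F^\perp$ and $\lin F$. The limits of the walks $Z^G$ fit
together into a diffusion $(\bar X,\bar Y)$ on $\{x\neq0\}$. We show in Section
\ref{s:away} that there is a number $\alpha_F\geq0$, the \emph{exponent} of $F$,
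such that
\begin{equation}\label{e:alpha}
\bP_x\big(|\bar X|\text{ reaches $r$ before $0$}\big)\asymp r^{-\alpha_F},
\qquad |x|=1,\ r\geq1.
\end{equation}

The walk $Z^F$ taken modulo the lattice $\Lambda=q(\Z^m\cap\lin F)$ is an
irreducible \emph{transversal chain} $\cX$. It has finitely many states with $X$
in any bounded set. Fix a state $o$, and let $T_o^+$ be the first return time to
$o$. If $\alpha_F>1$, then $T_o^+<\infty$ a.s.\ and the \emph{effective slide}
\[
c_F:=\E_o\big[Y(T_o^+)-Y(0)\big]\in\lin F
\]
is well defined, see Lemma \ref{l:cost}. For $F=\{0\}$ it is zero.

We call a junction $F$ \emph{critical} if $\dim F\geq1$, the IP holds for all $Z^G$
with $G\succ F$, and $\alpha_F=1$.

\begin{thm}\label{t:main}
Let $Z$ satisfy the three assumptions and have no critical junction. Then the
following statements are equivalent:
\begin{enumerate}
\item[(i)] $Z$ is diffusive;
\item[(ii)] $Z$ satisfies the invariance principle;
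\item[(iii)] the junctions $F$, examined in the order of increasing codimension,
all have $\alpha_F<2$, and $c_F=0$ whenever $\alpha_F>1$.
\end{enumerate}
In this case the limit is a self-similar strong Markov process. Its law and the
exponents $\alpha_F$ are determined by the covariance matrices of the chambers
and the vectors $v_G$ of the facets.
\end{thm}

This will follow by induction from a statement about a single junction.

\begin{thm}\label{t:junction}
Let $F$ be a junction, and let the IP hold for all $Z^G$ with $G\succ F$.
\begin{enumerate}
\item[(a)] If $\alpha_F<1$, or if $F=\{0\}$ and $\alpha_F<2$, then the IP holds for
$Z^F$.
\item[(b)] Let $1<\alpha_F<2$. If $c_F=0$, then the IP holds for $Z^F$. If
$c_F\neq0$, then $Z^F$ is not diffusive and, starting from $o$,
\[
\frac{\log|Y(n)|}{\log n}\to\frac{\alpha_F}2\quad\text{in probability}.
\]
\item[(c)] If $\alpha_F\geq2$, then $Z^F$ is not diffusive. If $\alpha_F>2$, the
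transversal chain is positive recurrent.
\end{enumerate}
When the IP holds, the limit is determined by the limits of $Z^G$, $G\succ F$.
\end{thm}

The thresholds have a simple meaning. Before it reaches the distance $R$ from
$F$, the walker visits $F$ about $R^{\alpha_F}$ times. These visits take a
negligible part of the time $R^2$ if $\alpha_F<2$. They move the walker by about
$c_FR^{\alpha_F}$, and this has to be compared with $R$. A facet corresponds to
the exponent $1$, which is why its slide survives in the limit.

\begin{exa}
Let $Z$ be the simple random walk on $\Z^3$ off the planes $z_1=0$ and $z_2=0$.
From either plane, far from the line $F=\{z_1=z_2=0\}$, let it step to each side
with probability $1/2$ and at the same time slide towards $F$ by a bounded amount
with mean $s>0$. Near $F$ use any rule allowed by the assumptions.

Let $(r,\vartheta)$ be the polar coordinates of $(|z_1|,|z_2|)$ and put
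\[
H=r^\beta\cos\big(\beta(\vartheta-\pi/4)\big),\qquad\beta=\frac4\pi\arctan s.
\]
The function $H$ is positive for $r>0$ and harmonic in the chambers. It satisfies
$\partial_2H-s\,\partial_1H=0$ at $\vartheta=0$, and the symmetric condition at
$\vartheta=\pi/2$. Hence $H(\bar X)$ is a local martingale, and $\alpha_F=\beta$ as
for the wedge in \cite{VW}.

If $s<1$, the IP holds and the rule near $F$ is forgotten. If $s>1$, the IP holds
exactly when $c_F=0$. Otherwise the walker travels along $F$ at the rate
$n^{(2/\pi)\arctan s+o(1)}$.
\end{exa}

\begin{rem}
Far from the membranes that do not contain $F$, add to the step from $o$ an
independent bounded $\Lambda$-valued step that vanishes with positive
probability. This changes neither $\cX$ nor the walks $Z^G$, $G\succ F$. It shifts
$c_F$ by the mean of the added step, which may be any vector of $\lin F$. Thus for
$1<\alpha_F<2$ and $\dim F\geq1$ the IP is destroyed by an arbitrarily small
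change, and it can always be restored by tuning. Tuning the junctions one after
another gives a canonical diffusion, as long as all exponents are less than $2$
and no junction is critical. In an orthant this constructs a reflected Brownian
motion without the completely-$\mathcal S$ condition.
\end{rem}

To prove Theorem \ref{t:junction} we cut the path into pieces close to $F$ and
pieces away from $F$. The latter converge by the induction hypothesis. The former
are negligible after a correction of $Y$, and the law of their end points is
asymptotically an eigenmeasure of a compact operator.

Section \ref{s:facet} deals with one membrane, and Section \ref{s:away} with the
motion away from a junction. The two theorems are proved in Section
\ref{s:proof}. In Section \ref{s:random} we turn to infinitely many random
membranes.

\section{A single membrane}\label{s:facet}

The next result adapts \cite{BPP} to thick membranes and general steps.

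\begin{prp}\label{p:facet}
Let $\cH=\{h\}$. Then the IP holds, and the limit is the unique in law solution of
\begin{equation}\label{e:facet}
\bar Z(t)=z+\int_0^t\Sigma(\bar Z(s))^{1/2}\,\di W(s)+vL(t).
\end{equation}
Here $L$ is the symmetric local time of $h(\bar Z)$ at $0$, and $v$ is a constant
vector. We have $|h(v)|<1$ if $K=\R^m$, and $h(v)=1$ if $K=\{h\geq0\}$.
\end{prp}

\begin{proof}
Write $Z=Xe+Y$, where $X=h(Z)$, $h(e)=1$ and $Y\in\ker h$. Define the transversal
chain $\cX$ as for a junction. It returns to the finite set
$B=\{|X|\leq N+A\|h\|\}$ a.s., so it is recurrent. Fix $o\in B$. Let $T_o$ be its
hitting time and let $\ell(n)$ be the number of visits to $o$ before time $n$.

For a function $g$ supported in $B$ put
$\varphi_g(x)=\E_x\sum_{k<T_o}g(\cX(k))$. This function is bounded. With $P$ the
transition operator and $\pi(g)=g(o)+P\varphi_g(o)$, the process
\begin{equation}\label{e:poisson}
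\varphi_g(\cX(n))+\sum_{k<n}g(\cX(k))-\pi(g)\ell(n)
\end{equation}
is a martingale.

The one-step drifts $g_\pm$ and $g_Y$ of $X^\pm$ and $Y$ are supported in $B$. Put
$p_\pm=\pi(g_\pm)$. If $K$ is a half-space, we omit $X^-$ and put $p_-=0$. We claim
that otherwise $p_\pm>0$, and that $p_+>0$ in either case. If not, then
$X^\pm+\varphi_{g_\pm}$ would be a non-constant superharmonic function, bounded
below, of an irreducible recurrent chain. This is impossible.

Let $|Z(0)|\leq CR$ and $n\leq CR^2$. The square of $X^\pm+\varphi_{g_\pm}$ has a
bounded drift, so $\E|X(n)|\leq CR$. By \eqref{e:poisson} we get
$\E\ell(n)\leq CR$. Taking $g=1_B$, the mean number of visits to $B$ is also at most
$CR$.

The conditional variance of an increment of \eqref{e:poisson} is
\[
(P\varphi_g^2-\varphi_g^2)+\big(\varphi_g^2-(P\varphi_g)^2\big).
\]
The first term telescopes in expectation, and the second one vanishes outside
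$B$. So this martingale has variance $O(R)$. Consequently, up to errors that are
uniformly $o(R)$ in probability,
\begin{equation}\label{e:doob}
X^\pm=X^\pm(0)+M^\pm+p_\pm\ell,\qquad Y=Y(0)+M^Y+\pi(g_Y)\ell,
\end{equation}
where $M^\pm$ and $M^Y$ are martingales with bounded increments. After rescaling,
these martingales are C-tight. So is $\ell$, since between two visits to $o$ the
increment of $p_+\ell$ equals that of $-M^+$ up to $o(R)$.

Next, let $f(x)=\sqrt{x^2+\e^2R^2}$ with $\e R\geq1$. The drift of $f(X)$ is at
least $-C$ in $B$. Outside $B$ it is non-negative, and it is at least $c/(\e R)$ if
$|X|\leq\e R$. Hence for $\e\leq1$ the mean time spent in $\{|X|\leq\e R\}$ is at
most $C\e R^2+CR$.

Thus every limit point spends zero time on the membrane and satisfies
\eqref{e:doob} without errors. Its martingale part has covariation
$\int\Sigma(\bar Z)\,\di t$, and the limit $\bar\ell$ grows only when $\bar X=0$.
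Tanaka's formula gives $L=(p_++p_-)\bar\ell$. This is \eqref{e:facet} with
\[
v=\frac{(p_+-p_-)e+\pi(g_Y)}{p_++p_-}.
\]

To prove uniqueness, rotate $W$ on each side so that $\bar X$ is driven by the
first coordinate $W_1$. Then $\bar X^+/p_+-\bar X^-/p_-$ solves a one-dimensional
equation without drift whose diffusion coefficient is a positive step function.
Its solution is pathwise unique by Nakao \cite{Nak}. In a half-space we use
Skorokhod's reflection instead. Finally, $\bar Y$ is an explicit functional of
$\bar X$ and $W$.
\end{proof}

Note that from a point of an interior facet the limit enters both adjacent
chambers at once.

\begin{lem}\label{l:basic}
Let $Z$ satisfy the IP, and let $F_0$ be its smallest face. Then $\bP_z$ is weakly
continuous in $z$. The limit is strong Markov, and it is invariant under Brownian
scaling and under translations by $F_0$. Started at $z\in F_0$, it immediately
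enters every open cone with vertex $z$ that meets $K$.
\end{lem}

\begin{proof}
The convergence holds along all sequences of initial points. This gives
continuity in $z$ and locally uniform convergence of the transition operators,
and hence the strong Markov property. The invariances follow from the definition
of $Z_R$ and from periodicity.

The limit spends no time on the membranes, so it reaches a chamber. There it is a
non-degenerate Brownian motion. With positive probability it can visit any open
subset of the chamber, or reach any of its facets and cross it if the facet is
interior. Since $K$ is convex, its chambers are connected through facets. So every
open set that meets $K$ is hit with positive probability.

By scaling, the probability of hitting a cone with vertex $z$ during $(0,t]$ does
not depend on $t$. It is positive, so it equals $1$ by Blumenthal's law.
\end{proof}

\section{The motion away from a junction}\label{s:away}

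We work under the hypothesis of Theorem \ref{t:junction}, and write $Z=Z^F$ and
$\alpha=\alpha_F$. We may then take $F$ to be the smallest face, so that
$K=K'\times F$, where $K'$ is a convex cone of dimension at least two. Annuli and
balls are understood as subsets of $K'$, and $S=K'\cap\{|x|=1\}$.

For a state $x$ of $\cX$, the symbols $|x|$ and $x/R$ refer to its $X$-coordinate.
For both the walk and its limit put
\[
\tau_b=\inf\{t\colon|X(t)|\geq b\},\qquad T_a=\inf\{t\colon|X(t)|\leq a\}.
\]
For the limit, $\{\tau_b<T_0\}$ means $\bigcup_{a>0}\{\tau_b<T_a\}$.

\begin{lem}\label{l:annulus}
There is a self-similar continuous strong Markov process
$\bar Z=(\bar X,\bar Y)$, defined until its exit from any annulus, with the
following property. Let $0<a<b$ and $Z_R(0)\to z=(x,y)$ with $a<|x|<b$. Then $Z_R$,
stopped at $\sigma=T_a\wedge\tau_b$, converges jointly with $\sigma$ to the stopped
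process $\bar Z$. The law of this pair is continuous in $z$.

For large $R$, the variables $\sigma$ and $\max_{t\leq\sigma}|Y_R(t)-Y_R(0)|$ have
exponential tails, uniformly in $R$ and in the initial state.
\end{lem}

\begin{proof}
By compactness there is $r>0$ with the following property. In any ball of radius
$3r$ centred over $\{a/2\leq|x|\leq2b\}$, the process $Z_R$ with $R$ large has the
transitions of some $Z^G_R$ with $G\succ F$.

Restart the walk each time it leaves a ball centred at its last starting point.
Choose the radii independently and uniformly in $[r,2r]$. For a given continuous
path, the exit time from a ball is a continuous functional for all but countably
many radii. So each piece converges, by the IP for $Z^G$.

By compactness modulo $\Lambda$, there is $t_1>0$ such that each piece lasts longer
than $t_1$ with conditional probability at least $1/2$. Hence the concatenations
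converge. The limits are consistent for different $a,b$ and agree locally with
the limits of the walks $Z^G$. Continuity, scaling and the Markov property follow
as in Lemma \ref{l:basic}.

Suppose that $\bar Z$ hits $\{|x|=a\}$ or $\{|x|=b\}$ at a point of a face $G$. The
radial direction belongs to $\lin G$. So each side of the sphere contains a
truncated open cone with vertex at that point which meets $K$. By Lemma
\ref{l:basic} the sphere is crossed immediately. Thus $\sigma$ is an a.s.\
continuous functional of the path.

From any point of the closed annulus, $\bar Z$ enters a chamber and then leaves
the closed annulus before time $1$ with positive probability. By compactness, the
walk leaves the annulus before time $1$ with probability bounded below. So
$\sigma$ has an exponential tail. By the choice of $t_1$, the number of restarts
before $\sigma$ has one too. Each piece has diameter at most $5r$, and the last
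claim follows.
\end{proof}

The process $\bar X$ is itself Markov. A bounded Borel function $u$ on an annulus
or on a punctured ball is called \emph{harmonic} if $u(\bar X)$ is a martingale
until the exit from any smaller annulus.

\begin{lem}\label{l:harmonic}
Let $D=\{a<|x|<b\}$, where $a\geq0$.
\begin{enumerate}
\item[(i)] Harmonic functions on $D$ are continuous. A uniformly bounded sequence
of them has a subsequence that converges locally uniformly to a harmonic
function. The same holds for uniformly bounded functions $u_R$ that are harmonic
for $\cX$ on $RD$, regarded as functions of $x/R$ with $R\to\infty$.
\item[(ii)] A harmonic function that attains its minimum or maximum in $D$ is
constant.
\item[(iii)] There is $\vartheta<1$ such that $\osc_Su\leq\vartheta\osc u$ for all
harmonic functions $u$ on $\{1/2<|x|<2\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Consider the functions $u_R$. The lazy version of a chamber walk has $n$-step
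laws from $z$ and $z'$ at total variation distance at most $C|z-z'|/\sqrt n$, see
\cite[Section 2.4]{LL}. Taking $n=\e R^2$ with small $\e$, we see that the $u_R$ are
asymptotically equicontinuous on compact subsets of the chambers. So a
subsequence converges there locally uniformly to a continuous function $u$.

Now let $x_R/R\to x$, where $x\in D$ is arbitrary. Let $\sigma$ be the exit time
from a smaller annulus that contains $x$. Given $\eta>0$, choose $t>0$ such that
$\bP_x(\sigma\leq t)\leq\eta$ and, on $\{t<\sigma\}$, the point $\bar X(t)$ a.s.\ lies
in a chamber. By optional stopping and Lemma \ref{l:annulus}, all limit points of
$u_R(x_R)$ are within $C\eta$ of $\bE_x[u(\bar X(t));t<\sigma]$.

Hence $u_R(x_R)$ has a limit that depends only on $x$. This means locally uniform
convergence to a continuous function, and harmonicity passes to the limit. The
same argument applies to harmonic functions of $\bar X$, with interior estimates
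for Brownian motion in the chambers. Applied to a constant sequence, it gives
continuity.

(ii) Let $u\geq0$ and $u(x)=0$. Then $u$ vanishes along the paths from $x$, so it
vanishes at a point of some chamber. The intersection of $D$ with a chamber is
connected because $\dim K'\geq2$. So $u=0$ on this intersection, and by continuity
on the adjacent facets. From an interior facet the process enters the next
chamber. Hence $u=0$ on $D$.

(iii) Otherwise (i) would give a harmonic function with values in $[0,1]$ that
takes both values $0$ and $1$ on $S$. This contradicts (ii).
\end{proof}

For $f\in C(S)$ and $x\in S$ put
\[
Qf(x)=\bE_x\big[f(\bar X(\tau_2)/2);\ \tau_2<T_0\big].
\]
The right-hand side is harmonic in $0<|x|<2$. By Lemma \ref{l:harmonic}(i), $Q$ is
a compact operator on $C(S)$.

If $f\geq0$ and $f\neq0$, this harmonic function is positive near some point of the
outer sphere inside a chamber. So $Qf>0$ on $S$ by Lemma \ref{l:harmonic}(ii).

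The Krein--Rutman theorem \cite{KR} states that a compact strongly positive
operator has a positive, algebraically simple eigenvalue with a positive
eigenfunction, and that the rest of its spectrum is strictly smaller in modulus.
Since $Q1\leq1$, we may write this eigenvalue as $2^{-\alpha}$ with $\alpha\geq0$.
Thus there are a function $\phi>0$ and a probability measure $\nu$ on $S$ such that
\begin{equation}\label{e:KR}
2^{j\alpha}Q^jf\to\nu(f)\,\phi\quad\text{uniformly on $S$, as }j\to\infty.
\end{equation}
By scaling,
$Q^jf(x)=\bE_x[f(2^{-j}\bar X(\tau_{2^j}));\tau_{2^j}<T_0]$. Taking $f=1$ proves
\eqref{e:alpha}.

By Dini's theorem, $\bP_x(\tau_B<T_a)\uparrow\bP_x(\tau_B<T_0)$ uniformly on $S$ as
$a\downarrow0$. Hence there is $c_0>0$ such that for every $B>1$, all sufficiently
small $a$ and all sufficiently large $r$,
\begin{equation}\label{e:escape}
\P_x(\tau_{Br}<T_{ar})\geq c_0B^{-\alpha},\qquad r\leq|x|\leq r+A.
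\end{equation}

The next lemma shows that the walk forgets the rule near the junction.

\begin{lem}\label{l:exit}
There are $C,\kappa>0$ such that for all $f\in C(S)$ with $|f|\leq1$ and all
$\e\in(0,1/2)$,
\[
\limsup_{R\to\infty}\ \sup_{|x|\leq\e R}
\Big|\E_xf\Big(\frac{X(\tau_R)}{|X(\tau_R)|}\Big)-\nu(f)\Big|\leq C\e^\kappa.
\]
\end{lem}

\begin{proof}
Denote the expectation by $u_R(x)$. This function is harmonic for $\cX$ in the
whole ball $\{|x|<R\}$. Let $u$ be a subsequential limit on $0<|x|<1$, and let $I_r$
be the interval $u(rS)$.

By the maximum principle for $u_R$, all its values on $\{|x|\leq rR\}$ are
asymptotically in $I_r$. In particular the intervals $I_r$ decrease as
$r\downarrow0$. Lemma \ref{l:harmonic}(iii) gives $|I_r|\leq\vartheta|I_{2r}|$ for
$r<1/2$. So $|I_r|\leq Cr^\kappa$, and the intervals shrink to a point $u_0$. It
remains to show that $u_0=\nu(f)$.

Stop the walk at $T_{aR}\wedge\tau_R$. Let $R\to\infty$ and then $a\to0$. After
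scaling we obtain
\[
u(2^{-j}x)-u_0=Q^j(f-u_0)(x),\qquad x\in S.
\]
If $\nu(f)\neq u_0$, then by \eqref{e:KR} the right-hand side has a strict constant
sign on $S$ for large $j$. This contradicts $u_0\in I_{2^{-j}}$.
\end{proof}

We also need to estimate several functionals of the path near $F$. A \emph{cost}
is a non-negative function $J(s,t)$ of the path of $\cX$ and of the increments of
$Y$ during $[s,t]$. It must increase with the interval and satisfy
$J(s,u)\leq J(s,t)+J(t,u)$. We say that $J$ has \emph{degree} $p>0$ if for all
$0<a<b$ and all large $r$,
\[
\E_xJ(0,T_{ar}\wedge\tau_{br})\leq C_{a,b}\,r^p,\qquad ar<|x|<br.
\]
By Lemma \ref{l:annulus}, the duration $t-s$ has degree $2$, and the oscillation of
$Y$ has degree $1$. The maximum of $|X|^p$ has degree $p$. The number of visits to
$o$ has every positive degree.

\begin{lem}\label{l:cost}
Let $J$ be a cost of degree $p$.
\begin{enumerate}
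\item[(i)] If $p>\alpha$, then $\E_xJ(0,\tau_r)\leq Cr^p$ for all $r\geq1$ and
$|x|\leq r$.
\item[(ii)] If $p<\alpha$, then $\cX$ is recurrent and
$\E_xJ(0,T_o)\leq C(1+|x|)^p$, where $T_o$ is the hitting time of $o$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Put $j(r)=\max_{|x|\leq r}\E_xJ(0,\tau_r)$. This is finite, because the ball
contains finitely many states and $\cX$ is irreducible. Choose $B$ so large that
$B^\alpha/c_0\leq B^p/2$, and choose $a$ as in \eqref{e:escape}.

Run the walk first until $T_{ar}\wedge\tau_{Br}$. Then run it in cycles, each going
until $\tau_r$ and then until $T_{ar}\wedge\tau_{Br}$. By \eqref{e:escape}, the mean
number of cycles before $\tau_{Br}$ is at most $B^\alpha/c_0$. Hence for large $r$
\[
j(Br)\leq\tfrac12B^pj(r)+Cr^p.
\]
Iteration and monotonicity give $j(r)\leq Cr^p$.

(ii) For $x\in S$, \eqref{e:alpha} gives
\[
\bE_x|\bar X(T_{1/B}\wedge\tau_B)|^p\leq B^{-p}+CB^{p-\alpha}\leq\tfrac14
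\]
if $B$ is large. By Lemma \ref{l:annulus} there is $r_0$ such that
\[
\E_x\big|X(T_{|x|/B}\wedge\tau_{B|x|})\big|^p\leq\tfrac12|x|^p,\qquad|x|\geq r_0.
\]
Let $\sigma_0=0,\sigma_1,\dots$ be the successive exit times of this kind. Let
$\Omega_n$ be the event that $|X(\sigma_i)|\geq r_0$ for all $i\leq n$. Then
$\E_x[|X(\sigma_n)|^p;\Omega_n]\leq2^{-n}|x|^p$.

So the finite set $\{|x|<r_0\}$ is reached a.s., at a mean cost of at most
$C\sum_n2^{-n}|x|^p$. From this set, $o$ is hit within a fixed number of steps with
probability bounded below. After a failure, the chain returns to the set at a
bounded mean cost. This proves (ii).
\end{proof}

\section{Proof of Theorems \ref{t:main} and \ref{t:junction}}\label{s:proof}

We keep the notation of Section \ref{s:away}. Again $\ell(n)$ is the number of
visits of $\cX$ to $o$ before time $n$.

\begin{lem}\label{l:corrector}
Let $\alpha>1$, and put $\chi(x)=\E_x[Y(T_o)-Y(0)]$.
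\begin{enumerate}
\item[(i)] We have $|\chi(x)|\leq C(1+|x|)$. There is a continuous function
$\bar\chi$ on $K'$, determined by $\bar Z$, such that $\chi(x_R)/R\to\bar\chi(x)$
whenever $x_R/R\to x$.
\item[(ii)] The process $M(n)=Y(n)+\chi(\cX(n))-c_F\ell(n)$ is a martingale. The sum
of its squared increments is a cost of degree $2$.
\end{enumerate}
\end{lem}

\begin{proof}
The bound on $\chi$ is Lemma \ref{l:cost}(ii) for the oscillation of $Y$. It gives
the convergence at $x=0$, with $\bar\chi(0)=0$.

For $x\neq0$ take $a<|x|<b$ and $\sigma=T_{aR}\wedge\tau_{bR}$. For large $R$,
\[
\chi(x_R)=\E_{x_R}[Y(\sigma)-Y(0)]+\E_{x_R}\chi(\cX(\sigma)).
\]
Divide by $R$. The first term converges to
$\bE_x[\bar Y(T_a\wedge\tau_b)-\bar Y(0)]$, by Lemma \ref{l:annulus} and uniform
integrability. By \eqref{e:alpha}, the second term is asymptotically at most
$C(a+b^{1-\alpha}|x|^\alpha)$ in absolute value. This tends to $0$ as $a\to0$ and
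$b\to\infty$. So the limit $\bar\chi(x)$ exists and is determined by $\bar Z$. It is
continuous because the convergence holds along all sequences.

By the Markov property, the drift of $Y+\chi(\cX)$ is $0$ at every state other than
$o$, and it is $c_F$ at $o$. So $M$ is a martingale. In an annulus of large size $r$
the state $o$ is not visited. There the mean sum of squared increments equals
$\E|M(\sigma)-M(0)|^2$, where $\sigma$ is the exit time. This is at most $Cr^2$ by (i)
and Lemma \ref{l:annulus}.
\end{proof}

\noindent\emph{Proof of Theorem \ref{t:junction}.}

\medskip\noindent
1. \emph{Cutting the path.} In case (a) put $V=Y$. In case (b) with $c_F=0$ put
$V=Y+\chi(\cX)$, which is a martingale. By Lemma \ref{l:corrector}(i), it suffices
to prove the convergence of $U_R=(X_R,V_R)$. In Steps 1--3, all times and radii
refer to the rescaled process.

Let $Z_R(0)\to(x,y)$. Fix $b>|x|+1$, and stop $U_R$ at $\tau_b$. Take
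$0<\e<\delta<1$, with $\delta<|x|$ if $x\neq0$. We cut the path into two kinds of
pieces. An \emph{outer} piece runs until $T_\e\wedge\tau_b$. If it ends at $T_\e$, it
is followed by an \emph{inner} piece, which runs until $\tau_\delta$ and is followed
by the next outer piece. The first piece is outer if $x\neq0$ and inner if $x=0$.

Let $I$ be the number of inner pieces and $\Theta$ their total duration. Let $D$ be
the maximum over $t$ of the modulus of the total increment of $V_R$ in inner pieces
up to time $t$. If $\e$ is small enough in terms of $\delta$ and $b$, and $R$ is
large, then \eqref{e:escape} and Lemma \ref{l:cost}(i) give
\begin{equation}\label{e:inner}
\E I\leq C_b\delta^{-\alpha},\qquad\E\Theta\leq C_b\delta^{2-\alpha}.
\end{equation}

If $F=\{0\}$, then $D=0$. If $\alpha<1$, Lemma \ref{l:cost}(i) for the oscillation of
$Y$ gives $\E D\leq C_b\delta^{1-\alpha}$. In case (b), the total increment in inner
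pieces is a martingale transform of $V_R$. So Doob's inequality and Lemmas
\ref{l:cost}(i) and \ref{l:corrector}(ii) give $\E D^2\leq C_b\delta^{2-\alpha}$. In all
cases $\Theta$ and $D$ are small in probability when $\delta$ is small, uniformly in
small $\e$ and large $R$.

\medskip\noindent
2. \emph{Tightness.} Delete the inner pieces and glue the outer ones together, so
that the second coordinate continues from where it stopped. Call the result
$\hat U_R$, and keep it constant after its last piece. The first coordinate jumps
by at most $3\delta$ where two pieces are glued. If $\lambda(t)$ is the time spent in
outer pieces up to $t$, then
\begin{equation}\label{e:compare}
|U_R(t)-\hat U_R(\lambda(t))|\leq3\delta+D,\qquad
0\leq t-\lambda(t)\leq\Theta,\qquad t\leq\tau_b.
\end{equation}

Fix $\delta$ and $\e$. The number of outer pieces is tight. By Lemma \ref{l:annulus}
they are C-tight, and their durations are bounded away from $0$ in probability. So
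over sufficiently short time intervals, $\hat U_R$ oscillates by at most $4\delta$
with probability close to one. The function $\lambda$ is $1$-Lipschitz and $\delta$
is arbitrary. Hence \eqref{e:compare} shows that the stopped processes $U_R$ are
C-tight.

Using \eqref{e:compare} once more, we find that the uniform distance between the
stopped process $U_R$ and $\hat U_R$ is small in probability when $\delta$ is small
and $R$ is large.

\medskip\noindent
3. \emph{Uniqueness of the limit.} Define $\hat U$ by gluing independent pieces of
$(\bar X,\bar Y)$ in case (a), or of $(\bar X,\bar Y+\bar\chi(\bar X))$ in case (b).
Each piece is run until $T_\e\wedge\tau_b$, and we stop after the first piece that
ends at $\tau_b$. If $x\neq0$, the first piece starts with $\bar X=x$. All other
pieces start with $\bar X/\delta$ distributed according to $\nu$. The initial value
of the second coordinate is the limit of $V_R(0)$.

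Let $\Phi$ be a continuous functional on the Skorokhod space with $|\Phi|\leq1$.
Discard the event that there are more than $n$ outer pieces. Then replace the
pieces of $\hat U_R$ by those of $\hat U$, one at a time, beginning with the last.

At each stage, the conditional expectation of $\Phi$ is a bounded continuous
function of the earlier pieces and of the starting point of the current piece. The
earlier pieces are tight. Given its starting point, the current piece converges by
Lemma \ref{l:annulus}. The law of the starting point is controlled by Lemma
\ref{l:exit} at the scale $\delta R$. Together with \eqref{e:inner}, this yields
\[
\limsup_{R\to\infty}\big|\E\Phi(\hat U_R)-\bE\Phi(\hat U)\big|
\leq Cn(\e/\delta)^\kappa+C_b\delta^{-\alpha}/n.
\]

Choose first $\delta$ small, then $n$ large, and then $\e$ small. By Step 2, all
limit points of the stopped processes $U_R$ are then arbitrarily close to the law
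of one and the same process $\hat U$. Hence they coincide. The limit is determined
by $\bar Z$, because $\nu$ and $\bar\chi$ are.

The time $\tau_b$ is at least the time needed to leave the annulus
$\{b/4<|x|<b\}$ from the radius $b/2$. By scaling, it tends to infinity in
probability as $b\to\infty$, uniformly in large $R$. So the stopping can be removed.
The limits of the outer pieces spend zero time on the membranes, and $\Theta$ is
arbitrarily small. Hence the limit spends zero time there. This proves the IP in
case (a), and in case (b) with $c_F=0$.

\medskip\noindent
4. \emph{A non-zero slide.} Let $1<\alpha<2$ and $c_F\neq0$, and start from $o$. The
variable $\ell(\tau_r)$ is geometric with mean $1/\P_o(\tau_r<T_o^+)$.

Lemma \ref{l:cost}(i) for the number of visits to $o$ shows that this mean is at
most $Cr^p$ for every $p>\alpha$. Lemma \ref{l:cost}(ii) for the maximum of $|X|^p$,
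with Markov's inequality, shows that it is at least $cr^p$ for every
$p\in(0,\alpha)$. So $\ell(\tau_r)=r^{\alpha+o(1)}$ in probability.

The ratio $\tau_r/r^2$ is bounded in probability by Lemma \ref{l:cost}(i). It is
bounded away from zero in probability by Lemma \ref{l:annulus}. Therefore
$\ell(n)=n^{\alpha/2+o(1)}$ in probability.

By Lemmas \ref{l:corrector} and \ref{l:cost}(i), the maximum of
$|Y(k)-Y(0)-c_F\ell(k)|$ over $k\leq\tau_r$ has mean at most $Cr$. Thus
\[
|Y(n)-c_F\ell(n)|\leq n^{1/2+o(1)}\quad\text{in probability}.
\]
This proves the asymptotics in (b). It also shows that the processes $Z_R$ are not
tight.

\medskip\noindent
5. \emph{Trapping.} Let $\alpha\geq2$, and suppose that $Z$ is diffusive. Every limit
point enters a chamber before time $1$ and moves there as a Brownian motion. So it
leaves $\{|x|\leq1\}$ before time $1$ with positive probability. By compactness,
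$\min_{|x|\leq R}\P_x(\tau_R\leq R^2)\geq c$ for large $R$. Hence
$\E_o\tau_R\leq CR^2$.

On the other hand, fix $n$ and put $r=2^{-i}R$ for $1\leq i\leq n$. Consider the
passages of $|X|$ from below $r/2$ to above $r$. For large $R$, each of them is
followed by a sojourn in $\{r/2<|x|<2r\}$ of mean duration at least $cr^2$. By
\eqref{e:alpha}, the walk then reaches $R$ before $r/2$ with probability at most
$C2^{-i\alpha}$.

So the mean time spent in this annulus before $\tau_R$ is at least
$c2^{i\alpha}r^2\geq cR^2$. No point lies in more than two of these annuli. Hence
$\E_o\tau_R\geq cnR^2$ for large $R$, with $c$ independent of $n$. This is a
contradiction.

For $\alpha>2$, positive recurrence is Lemma \ref{l:cost}(ii) for the duration.
\hfill$\Box$

\medskip\noindent
\emph{Proof of Theorem \ref{t:main}.} The tangent walks of $Z^F$ are $Z^F$ itself
and the walks $Z^G$ with $G\succ F$. Hence (iii) implies (ii), by Proposition
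\ref{p:facet}, Theorem \ref{t:junction} and induction on the codimension. The same
induction and Lemma \ref{l:basic} give the last assertion of the theorem. Clearly
(ii) implies (i).

Assume (i). We claim that every tangent walk $Z^F$ is diffusive. Choose
$w\in F\cap q\Z^m$. For each $b$ there is $k$ with the following property for large
$R$: in the ball of radius $bR$ about $0$, the walk $Z^F$ is the translate of $Z$ in
the ball about $[kR]w$. So the processes $Z^F_R$, stopped on leaving the ball of
radius $b$, are C-tight. Before the stopping, their limit points spend zero time on
the membranes.

For $b=1$, C-tightness along all sequences of initial points gives
\[
\lim_{s\downarrow0}\ \limsup_{R\to\infty}\ \max_{|z|\leq R/2}
\P_z\Big(\max_{n\leq sR^2}|Z^F(n)|\geq R\Big)=0.
\]
Apply this with $bR$ in place of $R$ and with $s=T/b^2$. It shows that the stopping
can be removed on every time interval $[0,T]$. This proves the claim.

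Now examine the junctions in the order of increasing codimension. Suppose that the
IP holds for all $G\succ F$. The walk $Z^F$ is diffusive and $F$ is not critical. So
Theorem \ref{t:junction} shows that $F$ satisfies the condition in (iii), and that
the IP holds for $Z^F$. \hfill$\Box$

\section{A random network of membranes}\label{s:random}

With infinitely many membranes, slides lead to super-diffusion even when they are
centred. Let every hyperplane $\{z_i=k\}$ be a membrane whose slide in the
direction $\mathrm e_j$, $j\neq i$, is $\xi_{ij}(k)$. We assume that $m\geq2$ and that
these variables are iid, with values in $[-1,1]$, mean zero and variance
$\sigma^2>0$. Given $\xi$, the walk starts at $0$ and has the transition
probabilities
\[
p(z,z\pm\mathrm e_j)=\frac{1\pm b_j(z)}{2m},\qquad
b_j(z)=\frac1{m-1}\sum_{i\neq j}\xi_{ij}(z_i).
\]
Here $\E$ denotes the average over both the walk and $\xi$.

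For $m=2$ and $\xi=\pm1$ this is the walk on the randomly oriented Manhattan
lattice. Bouchaud et al.\ \cite{BGKPR} predicted that its mean square displacement
is of order $n^{4/3}$. Ledger, T\'oth and Valk\'o \cite{LTV} proved the lower and
upper exponents $5/4$ and $3/2$, in the sense of Laplace transforms.

We obtain a lower bound with the predicted exponent, for the maximal displacement.
We do not prove the matching upper bound. The argument compares stationary
environments with different mean velocities, an idea used for the exclusion
process by Bal\'azs and Sepp\"al\"ainen \cite{BS}.

\begin{thm}\label{t:random}
For every $m\geq2$ there is $c>0$ such that for all $n\geq1$
\[
\E\max_{k\leq n}|Z(k)|^2\geq cn^{4/3}.
\]
Moreover, $\limsup_{n\to\infty}n^{-4/3}\,\E|Z(n)|^2>0$.
\end{thm}

\begin{proof}
1. Denote the first two coordinates of $Z$ by $X$ and $Y$, and put $u=\xi_{21}$. For
$|\e|<1$, let $\E^\e$ correspond to the environment in which the law of each $u(k)$
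is multiplied by the density $1+\e u(k)$.

Since $b_j$ does not depend on $z_j$, the matrix $p$ is doubly stochastic. The law of
the environment is translation invariant for every $\e$. So the environment seen
from the walker is stationary, and
\[
\E\Big[X(n)\prod_{|k|\leq n}(1+\e u(k))\Big]=\E^\e X(n)
=\frac nm\,\E^\e b_1(0)=\frac{n\e\sigma^2}{m(m-1)}.
\]
Comparing the coefficients of $\e$, we get
\begin{equation}\label{e:sumrule}
\sum_{|k|\leq n}\E[X(n)u(k)]=\frac{n\sigma^2}{m(m-1)}.
\end{equation}

2. Let $\mathcal R=\{Y(0),\dots,Y(n-1)\}$. The probability of a path with
$k\notin\mathcal R$ does not involve $u(k)$. So such paths contribute nothing to the
$k$th term of \eqref{e:sumrule}. The left-hand side therefore equals $\E[X(n)S]$,
where $S=\sum_{k\in\mathcal R}u(k)$.

When $Y$ first takes the value $k$, the variable $u(k)$ is independent of the path so
far and of the values of $u$ met earlier. Hence $S$ is a sum of martingale
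differences, and $\E S^2=\sigma^2\,\E|\mathcal R|$. The Cauchy--Schwarz inequality
gives
\[
\E X(n)^2\cdot\E|\mathcal R|\geq\frac{\sigma^2n^2}{m^2(m-1)^2}.
\]
Put $a=\E\max_{k\leq n}|Z(k)|^2$, so that $a\geq1$. The left-hand side is at most
$a(1+2\sqrt a)\leq3a^{3/2}$. This proves the first claim.

3. The increments of $Z$ are stationary. Every interval $[0,k]$ with $k\leq2^J$ is a
union of dyadic intervals of different lengths. Hence
\[
\Big\|\max_{k\leq2^J}|Z(k)|\Big\|_2\leq\sum_{j=0}^J2^{(J-j)/2}\,\|Z(2^j)\|_2.
\]
If $\E|Z(n)|^2=o(n^{4/3})$, the right-hand side would be $o(2^{2J/3})$. This
contradicts the first claim.
\end{proof}

\end{document}
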